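# Privately Answering Nonlinear Queries with Optimal Error

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the $\ell_\infty$-error of answering $k$ sensitivity-1 queries, not necessarily linear, with $(\epsilon,\delta)$-differential privacy. We first determine the optimal error up to an absolute constant. For databases of $n$ records from a universe $X$, $\epsilon\le1$ and $\delta\le 1/n^2$, it is

$$\Theta\left(\min\left\{n,\ \frac{k}{\epsilon},\ \frac{\sqrt{H\log(2k/H)\log(1/\delta)}}{\epsilon}\right\}\right),\qquad H=\min\{k,\ n\log|X|\}.$$

We then show that the familiar $\sqrt k$ dependence can be beaten for shortest-path distances. In any $N$-vertex graph with private edge weights, any $k$ distances can be released with error $\tilde O(k^{1/4})$, and this exponent is optimal. The error for all-pairs distances thereby drops from $\tilde O(N^{1/2})$ to $\tilde O(N^{1/3})$. For distances from a single source, the same mechanism gives error $N^{o(1)}$.

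## 1 Introduction

A curator holds a database and wants to publish the answers $d\in\mathbb R^k$ to $k$ queries. Each query has *sensitivity 1*: its answer changes by at most 1 between neighboring databases. The published vector $\tilde d$ must come from an $(\epsilon,\delta)$-differentially private mechanism $\mathcal M$ [DMNS06, DR14]. That is, for all neighbors $x,x'$ and all events $S$,

$$\Pr[\mathcal M(x)\in S]\le e^\epsilon\Pr[\mathcal M(x')\in S]+\delta .$$

The error of the mechanism is $\|\tilde d-d\|_\infty$.

If nothing else is assumed, the best possible error is known. Steinke and Ullman [SU16] proved a lower bound of order $\sqrt{k\log(1/\delta)}/\epsilon$ in the usual range of $\delta$, and came within a factor $\sqrt{\log\log k}$ of it. Ganesh and Zhao [GZ20] lowered this factor to $\sqrt{\log\log\log k}$. Dagan and Kur [DK22] and Ghazi, Kumar and Manurangsi [GKM21] removed it.

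That answer ignores both the size of the database and the structure of the queries. For *linear* queries, which are sums over records, a large theory accounts for both [HR10, NTZ13, BUV14, LT25, Fit26]. Much less is known for nonlinear queries. We consider two basic questions about them, for which the best earlier results we know of are the following.

* **Arbitrary queries on a bounded database.** Suppose the database lies in $X^n$. The median mechanism [RR10, DR14] has error about $\sqrt{n\log|X|\log(1/\delta)}\cdot\log k/\epsilon$; see also [DRV10]. The lower bound inherited from linear queries [BUV14, LT25] is of order $\big(n\log k\sqrt{\log|X|\log(1/\delta)}/\epsilon\big)^{1/2}$. The two disagree in their dependence on each of $k$, $|X|$, $\epsilon$ and $\delta$. For $\delta=0$, De [De12] showed that nonlinear queries can be harder than linear ones.

* **Distance queries.** In Sealfon's model [Sea16], an $N$-vertex graph is public and its edge weights are private. All pairwise distances can be released with error $\tilde O(N^{1/2})$ [FLL22, CGK+23]. Those mechanisms apply the generic $\sqrt k$ bound to distances between sampled vertices. The best lower bound is $\tilde\Omega(N^{1/4})$ [BDG+24].

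### 1.1 Our Results and Techniques

Throughout, $0<\epsilon\le1$ and $0<\delta\le1/4$. Logarithms are natural unless a base is shown. Two databases in $X^n$ are neighbors if they differ in one coordinate.

Let $\mathrm{Err}(n,k,X,\epsilon,\delta)$ be the optimal worst-case expected error of an $(\epsilon,\delta)$-private mechanism, for the hardest choice of $k$ sensitivity-1 queries on $X^n$. Our first result settles the first question.

**Theorem 1.** *Let $n\ge2$, $|X|\ge2$, $k\ge1$ and $\delta\le1/n^2$, and put $H=\min\{k,n\log|X|\}$. Then, with absolute implied constants,*

$$\mathrm{Err}(n,k,X,\epsilon,\delta)=\Theta\left(\min\left\{n,\ \frac k\epsilon,\ \frac{\sqrt{H\log(2k/H)\log(1/\delta)}}{\epsilon}\right\}\right).\tag{1}$$

So the $\sqrt k$ rate remains optimal until the error becomes trivial or $k$ reaches the number of bits in the database. After that the error grows only like $\sqrt{\log k}$. For large $k$, error $\alpha n$ needs $n=\Theta\big(\log|X|\log k\log(1/\delta)/(\alpha\epsilon)^2\big)$ records. This exceeds the requirement for linear queries by a factor $\sqrt{\log|X|\log(1/\delta)}/\epsilon$.

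As in [SU16, GZ20], our mechanism first answers most queries well and then repairs the outliers. The first stage (Section 2) keeps a posterior on the database and runs soft threshold tests. Privacy is charged only for positive outcomes, as in sparse vector and the target-charging technique [CL23]. The identity behind Herbst's argument [BLM13] shows that a query which is not yet sub-Gaussian yields a test with high information per unit charge. The total information is at most $n\log|X|$, so the tests end within budget. The second stage (Section 3) locates the outliers by two-stage group testing [DGV05].

The lower bound (Section 4) is a reconstruction attack [DN03]. It stores a message in the database using an update-efficient code (cf. [MCW14]). Its queries are distances to sets of codewords, in the spirit of [De12].

For the second question, let $G$ be a public simple graph on $N\ge3$ vertices, directed or undirected. The database is a vector $w$ of nonnegative edge weights, and $w,w'$ are neighbors if $\|w-w'\|_1\le1$. Each distance is then a sensitivity-1 query. Reachability is public, so we ignore unreachable pairs.

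**Theorem 2.** *Let $U=\sqrt{\log(1/\delta)}/\epsilon$. For every $G$ there are $(\epsilon,\delta)$-private mechanisms that, with probability $1-O(1/N)$, release:*

*(a) the distances of any $k$ given pairs with error $O(k^{1/4}\log^9N)\cdot U$;*

*(b) all pairwise distances with error $O(N^{1/3}\log^9N)\cdot U$;*

*(c) all distances from a given source with error $\exp\big(O(\sqrt{\log N\log\log N})\big)\cdot U$.*

The $\tilde\Omega(N^{1/4})$ lower bound of [BDG+24] needs only $\tilde O(N)$ pairs, so the exponent in (a) is optimal. For all pairs, a gap between $N^{1/4}$ and $N^{1/3}$ remains.

If each edge lies on at most $\lambda$ of the shortest paths, one expects error $\sqrt\lambda$. The difficulty is that the paths are themselves private. We therefore work with the value of a capacity-constrained routing problem, as in the flow-based Lipschitz extensions of [KNRS13]. We split this value among the queries using a variant of Owen's formula for the Shapley value [Owe72]. Bessel's inequality bounds the $\ell_2$-sensitivity of the resulting vector by about $\sqrt\lambda$. To bring $\lambda$ down to about $\sqrt k$, we privately select hubs and recursively release the distances between them (Section 5).

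Both theorems are information-theoretic. The queries are given in advance, and we do not claim polynomial running time.

### 1.2 Preliminaries

We use basic composition, together with group privacy [DR14]: for databases differing in at most $g$ records,

$$\Pr[\mathcal M(x)\in S]\le e^{g\epsilon}\Pr[\mathcal M(x')\in S]+ge^{(g-1)\epsilon}\delta.\tag{2}$$

**Theorem 3** ([SU16], [GKM21]). *Any $k$ sensitivity-1 queries can be answered with $(\epsilon,\delta)$-privacy and expected error $O\big(\min\{k,\sqrt{k\log(1/\delta)}\}/\epsilon\big)$.*

In Section 5, a mechanism has *cost* $\rho$ if it satisfies $\rho$-zero-concentrated differential privacy.

**Fact 4** ([BS16], [MT07]).

1. Costs add under adaptive composition. Cost $\epsilon^2/(16\log(1/\delta))$ implies $(\epsilon,\delta)$-privacy.
2. The Gaussian mechanism releases $m$ numbers of joint $\ell_2$-sensitivity $\Delta$ at cost $O(\Delta^2\log(2m/\beta)/\gamma^2)$. Its error is at most $\gamma$ except with probability $\beta$.
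3. The exponential mechanism with parameter $\epsilon_0$ has cost $\epsilon_0^2/2$. Given $M$ candidates whose scores have sensitivity $\Delta$, it picks one within $(2\Delta/\epsilon_0)\log(M/\beta)$ of the best, except with probability $\beta$.

## 2 A Soft Sparse Vector Mechanism

Let $f=(f_1,\dots,f_k)$ be sensitivity-1 queries on $X^n$. In this section $H=n\log|X|$ and $q=\log(1/\delta)>1$. Write $\|z\|_{(B)}$ for the $B$-th largest absolute value of an entry of $z$.

**Proposition 5.** *Let $1\le B\le k$ be an integer, let $\ell=\log(3k/B)$, and suppose $\ell q\le H$. There is an $(\epsilon,\delta)$-private mechanism whose output $\hat d$ satisfies, for every $x$,*

$$\mathbb E\|\hat d-f(x)\|_{(B)}\le 360\sqrt{H\ell q}/\epsilon .$$

The mechanism reads the database only through the following tests. For $j\in[k]$ and real $\beta$, the *test* $(j,\beta)$ answers "yes" with probability

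$$p(x)=\tfrac12\exp\Big(\beta f_j(x)-\max_{y\in X^n}\beta f_j(y)\Big).$$

A "yes" incurs a *charge* of $\beta^2$. A "no" incurs no charge.

### 2.1 Privacy Guarantees

**Lemma 6.** *Consider an adaptive sequence of tests that halts almost surely on every database. Suppose every test has $|\beta|\le\epsilon/(40q)$, and the total charge never exceeds $\rho:=\epsilon^2/(64q)$. Then the transcript is $(\epsilon,\delta)$-private.*

*Proof.* Fix neighbors $x,x'$ and put $\nu=4q/\epsilon$. Consider one test, and let $u=\nu|\beta|\le1/10$ and $p'=p(x')\le1/2$. Write

$$p(x)=p'(1+a),\qquad 1-p(x)=(1-p')(1-a'),\qquad a'=\frac{p'a}{1-p'} .$$

Then $e^{-|\beta|}\le1+a\le e^{|\beta|}$, so $|a'|\le|a|\le1.1|\beta|$. We have $(1+z)^\nu\le1+\nu z+\nu^2z^2$ whenever $|\nu z|\le1$. The linear terms cancel in the following sum, giving

$$p'(1+a)^\nu+(1-p')(1-a')^\nu\le1+2p'\nu^2a^2\le1+3p'u^2 .$$

Multiplying the first term by $e^{-8u^2}$ lowers it by at least $p'e^{-u}\cdot4u^2\ge3p'u^2$. The sum is then at most 1.

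Let $Z$ be the likelihood ratio of the transcript under $x$ and $x'$. We have shown that $Z^\nu\exp(-8\nu^2\cdot\text{charge})$ is a nonnegative supermartingale under $x'$. Hence, for the final transcript,

$$\mathbb E_x[Z^{\nu-1}]=\mathbb E_{x'}[Z^\nu]\le e^{8\nu^2\rho}=e^{2q}.$$

Markov's inequality gives $\Pr_x[Z>e^\epsilon]\le e^{2q-(\nu-1)\epsilon}\le e^{-q}=\delta$. ∎

### 2.2 Error Guarantees

*Proof of Proposition 5.* First suppose $x$ is drawn from a public prior with full support. Let $\mu$ be the posterior given the tests so far, and define

$$\Lambda_j(\beta)=\frac1\beta\log\mathbb E_\mu e^{\beta f_j},\qquad \Lambda_j(0)=\mathbb E_\mu f_j .$$

For the test $(j,\beta)$, with $\bar p=\mathbb E_\mu p$, differentiation gives

$$\mathbb E_\mu\big[p\log(p/\bar p)\big]=\beta^2\bar p\,\Lambda_j'(\beta).\tag{3}$$

In particular, $\Lambda_j$ is nondecreasing.

**The mechanism.** Let $\sigma=40\sqrt{Hq}/\epsilon$, so that $\sigma^2=25H/\rho$. Phase $i=0,1,2,\dots$ uses

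$$\sigma_i=2^i\sigma,\qquad \beta_i=\sqrt\ell/\sigma_i,\qquad \rho_i=2^{-i-2}\rho .$$

Call query $j$ *settled* if $\Lambda_j(\beta_i)-\Lambda_j(-\beta_i)\le3\sigma_i^2\beta_i$. Phase $i$ repeats the following steps.

* If all queries are settled, halt and output $\hat d=\mathbb E_\mu f$.
* Otherwise, take an unsettled $j$ and a $\beta$ with $\beta_i^-\le|\beta|\le\beta_i$ and $\Lambda_j'(\beta)\ge\sigma_i^2$. Run the test $(j,\beta)$ and update $\mu$.
* If the charge incurred in this phase has reached $\rho_i$, go to phase $i+1$.

Here $\beta_i^-=\beta_i\min\{1,\sigma_i^2/n^2\}$. To see that a suitable $\beta$ exists, note that $f_j$ takes values in an interval of length $n$. Hoeffding's lemma therefore gives $\Lambda_j(\beta_i^-)-\Lambda_j(-\beta_i^-)\le\sigma_i^2\beta_i$. So $\Lambda_j$ increases by more than $2\sigma_i^2\beta_i$ on the rest of $[-\beta_i,\beta_i]$, and its derivative exceeds $\sigma_i^2$ somewhere there.

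**Progress.** We have $(1-p)\log\frac{1-p}{1-\bar p}\ge\bar p-p$. So the mutual information between $x$ and the outcome of a test is at least the left side of (3). This is at least $\sigma_i^2\beta^2\bar p$, which is $\sigma_i^2$ times the expected charge of the test.

The entropy of $\mu$ is at most $H$ when a phase begins. By the chain rule, the expected charge of phase $i$, given any history leading to it, is at most $H/\sigma_i^2$. The phase therefore exhausts its budget with probability at most $H/(\sigma_i^2\rho_i)\le1/4$. Consequently phase $i$ is reached with probability at most $4^{-i}$.

Within a phase, the information per test is bounded below by a positive constant, because $|\beta|\ge\beta_i^-$ and $p\ge e^{-\beta_in}/2$. So the mechanism halts almost surely. Since the prior has full support, it does so on every database.

**Privacy.** The assumption $\ell q\le H$ gives $\beta_i\le\epsilon/(40q)$ and $\beta_i^2\le\rho_i$. The total charge is thus at most $\sum_i2\rho_i=\rho$, and Lemma 6 applies.

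**Error.** Suppose the mechanism halts in phase $i$. Since $\Lambda_j(-\beta_i)\le\hat d_j\le\Lambda_j(\beta_i)$ and $j$ is settled,

$$\mathbb E_\mu e^{\pm\beta_i(f_j-\hat d_j)}\le e^{3\sigma_i^2\beta_i^2}=e^{3\ell}.$$

Summing over $j$ and both signs gives $B\,\mathbb E_\mu\exp(\beta_i\|\hat d-f\|_{(B)})\le2ke^{3\ell}$. By Jensen's inequality,

$$\mathbb E_\mu\|\hat d-f\|_{(B)}\le4\ell/\beta_i=4\sigma_i\sqrt\ell .$$

The expectation under the prior is therefore at most $\sum_i4^{-i}\cdot4\sigma_i\sqrt\ell=8\sigma\sqrt\ell$.

**Removing the prior.** Consider all $(\epsilon,\delta)$-private mechanisms with outputs in the convex hull of $f(X^n)$. They are closed under mixtures, so their risk vectors $\big(\mathbb E\|\hat d-f(x)\|_{(B)}\big)_{x\in X^n}$ form a bounded convex set.

Suppose no vector in this set had all coordinates at most $9\sigma\sqrt\ell$. The separating hyperplane theorem would then give a prior under which every such mechanism has risk at least $9\sigma\sqrt\ell$. A small perturbation of this prior has full support and contradicts the bound above. ∎

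## 3 Composition with Group Testing

Proposition 5 leaves fewer than $B$ large errors. We find them with the following standard design.

**Lemma 7.** *For $1\le B\le k$ there are $M=\lceil10B\log(3k/B)\rceil$ sets $S_i\subseteq[k]$ with this property: for all disjoint $T,T'\subseteq[k]$ with $|T|=B-1$ and $|T'|=B$, some $S_i$ misses $T$ and meets $T'$.*

*Proof.* Put each index in each set independently with probability $1/B$. One set works for a given pair $(T,T')$ with probability at least $e^{-1}(1-e^{-1})>1/5$. There are at most $(ek/B)^{2B}$ pairs, and $(ek/B)^{2B}e^{-M/5}<1$. ∎

*Proof of the upper bound in Theorem 1.* Publishing the answers for a fixed database has error at most $n$. Theorem 3 gives the second term of (1), and also the third term when $k\le n\log|X|$.

So let $k>H=n\log|X|$. Put $\ell_0=\log(3k/H)$ and $q'=\log(3/\delta)$. If $2\ell_0q'>H$, the third term of (1) is $\Omega(n)$ and we are done. Otherwise take $B=\lceil H/\ell_0\rceil$. Then $\ell=\log(3k/B)\le2\ell_0$, so $\ell q'\le H$ and $B\ell=O(H)$.

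Run three steps, each with privacy $(\epsilon/3,\delta/3)$.

1. Obtain $\hat d$ from Proposition 5. Let $z_j=|f_j(x)-\hat d_j|$.
2. Use Theorem 3 to answer the $O(H)$ sensitivity-1 queries $\max_{j\in S_i}z_j$, with error $e_1$. Let $u_j$ be the smallest answer among the sets containing $j$, or $\infty$ if there is none.
3. Use Theorem 3 to answer afresh the $\min\{2B,k\}=O(H)$ queries $f_j$ with the largest $u_j$, with error $e_2$. Keep $\hat d_j$ for all other $j$.

We always have $z_j\le u_j+e_1$. Let $T$ index the $B-1$ largest entries of $z$. By Lemma 7, all but at most $2B-2$ indices lie in a set that misses $T$. Each such index has $u_j\le\|z\|_{(B)}+e_1$.

Every index kept in step 3 therefore has $z_j\le\|z\|_{(B)}+2e_1$. The final error is at most $\|z\|_{(B)}+2e_1+e_2$, whose expectation is $O(\sqrt{H\ell_0q'}/\epsilon)$. ∎

## 4 A Matching Lower Bound

Now $H=\min\{k,n\log|X|\}$ and $q=\log(1/\delta)\ge2\log n$. Let $\kappa>0$ be a sufficiently small absolute constant, and set

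$$b=\min\{q/2,\ \kappa H/16,\ \epsilon n\}.$$

Suppose first that $b<16$. Then one of $n$, $k$, $\epsilon n$ is $O(1)$, so (1) is $O(\min\{n,1/\epsilon\})$. Take two databases at Hamming distance $g=\lceil\min\{n,1/\epsilon\}/10\rceil$, and query the distance to the first. If the error were below $g/2$ with probability $0.9$ on both, (2) would give $0.9\le0.1e^{1.1}+e^{0.1}/4$, which is false. So the expected error is $\Omega(g)$, as needed.

From now on $b\ge16$. Let $\Sigma$ be an alphabet of size $\lfloor e^b\rfloor$, and put

$$s=\left\lfloor\frac b{8\epsilon}\right\rfloor,\qquad m=\left\lfloor\min\left\{\frac{\kappa H}{16b},\ \Big(\frac{\epsilon n}b\Big)^2\right\}\right\rfloor\ge1 .$$

If $m\ge2$, then $b=q/2\ge\log n$, and so $\log m\le2b$. Also $s\ge b/16$. In all cases we therefore have

$$4m|\Sigma|^2\le e^{5b}\le e^{80s},\qquad |\Sigma|^{2m}\le e^{\kappa H/8}.\tag{4}$$

**Lemma 8.** *There is a map $E:\Sigma^m\to X^n$ with two properties. Changing one symbol changes at most $4s$ records. Words differing in $t$ symbols map to databases differing in at least $\frac\kappa{32}\min\{st,n\}$ records.*

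*Proof.* Identify $X$ with a cyclic group, and split the $n$ positions into halves of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. For each $i\in[m]$ and $a\in\Sigma$, build $E_i(a)\in X^n$ by throwing $s$ independent uniform balls into each half. A ball in the first half adds 1 to its position. A ball in the second half adds an independent uniform element of $X$.

Let $E(v)=\sum_iE_i(v_i)$. The first property is immediate. If $v,v'$ differ in $t$ symbols, then $E(v)-E(v')$ is a signed sum of $r=2st$ independent balls in each half.

*Case $r\le\kappa n$.* In the first half, each ball lands on an occupied position with conditional probability at most $3\kappa$. Except with probability $2^r(3\kappa)^{r/4}\le e^{-40r}$, at most $r/4$ balls do so. Then at least $r/2=st$ positions hold exactly one ball, and these entries are nonzero.

*Case $r>\kappa n$.* Let $O$ be the number of occupied positions in the second half, and let $o=\lfloor\kappa n/2\rfloor$. A union bound over sets of $o$ positions gives

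$$\Pr[O\le o]\le e^o\kappa^{r-o}\le e^r\kappa^{r/2}\le e^{-40r}.$$

The occupied positions hold independent uniform values. At most $O/16$ of them are nonzero with probability at most $(16e)^{O/16}|X|^{-15O/16}\le|X|^{-O/2}$. So at least $\kappa n/32$ entries are nonzero, except with probability $e^{-40r}+|X|^{-\kappa n/4}$.

The vector $E(v)-E(v')$ depends only on where $v$ and $v'$ differ and on their symbols there. There are at most $(m|\Sigma|^2)^t$ such patterns for each $t$, and at most $|\Sigma|^{2m}$ in total. By (4), the overall failure probability is at most $\sum_{t\ge1}4^{-t}+e^{-\kappa H/8}<1$. ∎

Call two words *far* if they differ in at least $m/2$ symbols. Put

$$\ell=\min\left\{\lceil m/2\rceil,\ 1+\left\lfloor\tfrac13\log(k/H)\right\rfloor\right\},\qquad \Delta=\sqrt{m\ell}/4 .$$

**Lemma 9.** *There are functions $g_j(v)=\sum_i\xi_{j,i}(v_i)$ for $j\in[k]$, with all $\xi_{j,i}(a)\in\{\pm1\}$, such that every far pair $v,v'$ has some $j$ with $g_j(v)\le0$ and $g_j(v')\ge\Delta$.*

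*Proof.* Choose the signs independently and uniformly. Suppose $v,v'$ differ in $t\ge m/2$ symbols. Then $g_j(v)=Z_0+Z_1$ and $g_j(v')=Z_0+Z_2$, where $Z_0,Z_1,Z_2$ are independent sums of $m-t$, $t$ and $t$ signs.

Split $Z_1=Z_1'+Z_1''$, where $Z_1'$ has $m-t$ terms. By symmetry, with probability at least $1/16$ we have $|Z_1'|\ge|Z_0|$, $Z_0\ge0$, $Z_1'\le0$ and $Z_1''\le0$. On this event $g_j(v)\le0$ and $g_j(v')\ge Z_2$.

Next split $Z_2$ into $\ell$ blocks of at least $m/(4\ell)$ terms each. By the Paley–Zygmund inequality, a sum of $r$ signs is at least $\sqrt r/2$ with probability at least $3/32>e^{-3}$. Hence $\Pr[Z_2\ge\Delta]\ge e^{-3\ell}$.

A given $j$ thus works with probability at least $e^{-3\ell}/16\ge H/(400k)$. All $k$ fail with probability at most $e^{-H/400}$. A union bound over the pairs, using (4), finishes the proof. ∎

*Proof of the lower bound in Theorem 1.* Let $f_j(x)$ be the Hamming distance from $x$ to $\{E(v):g_j(v)\le0\}$, or 0 if this set is empty. These queries have sensitivity 1.

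A word with $g_j\ge\Delta$ differs in at least $\Delta/2$ symbols from every word with $g_j\le0$. By Lemmas 8 and 9, far words therefore satisfy

$$\|f(E(v))-f(E(v'))\|_\infty\ge\alpha:=\frac\kappa{32}\min\{s\Delta/2,\ n\}.$$

Suppose a private mechanism has expected error at most $\alpha/5$. Run it on $E(v)$ for uniform $v$, and let $\hat v$ be the word whose answer vector is nearest to the output. With probability at least $1/2$ the error is below $\alpha/2$, and then $\hat v$ is not far from $v$. So some position $i$ has $\Pr[\hat v_i=v_i]\ge1/4$.

Now replace $v_i$ by a fresh uniform symbol before encoding. This changes at most $4s\le n$ records and makes $\hat v_i$ independent of $v_i$. By (2),

$$\Pr[\hat v_i=v_i]\le e^{b/2}\big(1/|\Sigma|+n\delta\big)\le2e^{-b/2}+\delta^{1/4}<1/4 .$$

This is a contradiction, so the optimal error is $\Omega(\min\{s\sqrt{m\ell},n\})$.

It remains to compare this with (1). Recall that $s=\Theta(b/\epsilon)$.

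* If the second term attains the minimum defining $m$, then $s\sqrt m=\Omega(n)$.
* Otherwise $m=\Theta(H/b)$. If also $\ell=\lceil m/2\rceil$, then $s\sqrt{m\ell}=\Omega(H/\epsilon)=\Omega(\min\{k/\epsilon,n\})$.
* In the remaining case $m\ge2$, so $b=q/2$, and $\ell=\Theta(\log(2k/H))$. Then $s\sqrt{m\ell}$ has the order of the third term of (1). ∎

## 5 Distance Queries

Let $L=2\lceil\log_2N\rceil+2$. Let $Q$ be a set of at most $k\le N^2$ vertex pairs, with true distances $d_j$. The mechanism maintains two public objects:

* an estimate $\theta_j$ for each $j\in Q$;
* a set of *shortcuts*, which are extra arcs with nonnegative lengths.

The shortcuts are *sound* if each is at least as long as the true distance between its ends. We write $b_j=\max\{\theta_j-d_j,0\}$.

A *routing* assigns to each of some pairs $j\in Q$ a simple path joining that pair, made of edges and shortcuts. The *profit* of the path is $\theta_j$ minus its length, and the *value* of the routing is its total profit. Its *load* is the largest number of its paths through one edge of $G$. Shortcuts do not count toward the load.

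The value of a fixed routing of load at most $\lambda$ has sensitivity $\lambda$. So does the maximum over any public family of such routings. Let $\mathrm{val}(\lambda)$ be the maximum over all routings of load at most $\lambda$.

For a vertex set $A$, the *head* of a path is the part before its first vertex in $A$. Its *tail* is the part after its last vertex in $A$. If the path avoids $A$, both are the whole path. Let $\mathrm{val}(\lambda;A)$ be the largest value of a routing of load at most $\lambda$ in which every edge of $G$ lies in at most $\lambda/4$ heads and at most $\lambda/4$ tails.

### 5.1 Hubs and Marginal Values

**Lemma 10.** *Given at most $B$ simple paths and $\lambda>0$, there is a set $A$ of at most $16LB/\lambda$ vertices such that every edge lies in at most $\lambda/4$ heads and at most $\lambda/4$ tails.*

*Proof.* Start with $A=\emptyset$. Call an edge *heavy* if it lies in more than $\lambda/4$ heads. In a head with $r$ heavy edges, call the first $\lceil r/2\rceil$ of them *early*.

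At least half of the incidences between heads and heavy edges are early. So as long as a heavy edge exists, some heavy edge is early in more than $\lambda/8$ heads. Add both of its ends to $A$. In each of those heads, $r+1$ drops by a factor of at least 2.

Heads only shrink, and so does the set of heavy edges. Each path is therefore cut in this way at most $\log_2N$ times. The process stops after at most $8B\log_2N/\lambda$ steps, having added at most $8LB/\lambda$ vertices. Now do the same for tails, which can only shorten the heads further. ∎

The next lemma turns a bound on the sensitivity of a set function into an $\ell_2$ bound for a vector. Let $J_r$ contain each element of $Q$ independently with probability $r$.

**Lemma 11.** *Let $F:2^Q\to\mathbb R$ depend on the database. Suppose $F(\emptyset)=0$ and each $F(J)$ has sensitivity $c$. For $0<p\le1/2$, define*

$$g_j=\frac1p\int_0^p\mathbb E\big[F(J_r\cup\{j\})-F(J_r\setminus\{j\})\big]\,dr .$$

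*Then $\sum_jg_j=\mathbb E[F(J_p)]/p$, and $g$ has $\ell_2$-sensitivity at most $3c/\sqrt p$.*

*Proof.* Let $D_j(r)$ denote the integrand. Differentiating the polynomial $\mathbb EF(J_r)$ in $r$ gives $\sum_jD_j(r)$, which proves the first claim.

The random variables $(\mathbf 1[j\in J_r]-r)/\sqrt{r(1-r)}$ are orthonormal. Their inner products with $F(J_r)$ are $\sqrt{r(1-r)}\,D_j(r)$. Let $F'$ and $D'$ come from a neighboring database. Bessel's inequality, applied to $F-F'$, gives

$$\|D(r)-D'(r)\|_2\le\frac c{\sqrt{r(1-r)}}\le c\sqrt{2/r}.$$

Averaging over $r\in(0,p)$ gives $2\sqrt2\,c/\sqrt p$. ∎

### 5.2 The Mechanism

The procedure $\mathsf{Dist}(Q,k,\eta)$ aims for error $\eta$. Its parameters are

$$\gamma=\frac\eta{10L^2},\qquad t=200L^6,\qquad\lambda_0=16Lt\sqrt k,\qquad k'=k/t^2 .$$

Every use of Fact 4 has failure probability $N^{-10}$.

1. Release the $d_j$ by the Gaussian mechanism with error $\gamma N$. Add $\gamma N$ to each answer to obtain $\theta_j$.
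2. For $B=k,k/2,k/4,\dots$, while $B\ge1$, run the following *round*.
   * (a) Discard all shortcuts. For $\lambda=B,B/2,\dots$, while $\lambda>\lambda_0$:
     * Select a vertex set $A$ with $|A|\le16LB/\lambda$ by the exponential mechanism, with score $\mathrm{val}(\lambda;A)$ and parameter $\epsilon_0=52L^2/\gamma$.
     * Call $\mathsf{Dist}(A\times A,k',\gamma)$. For each answer $a_{xy}$, add a shortcut from $x$ to $y$ of length $\max\{0,a_{xy}+\gamma\}$.
   * (b) Let $F(J)$ be the largest value of a routing of load at most $L$ that uses only pairs in $J$. Form $g$ as in Lemma 11, with $p=1/(2\lambda_0)$. Release $\tilde g$ by the Gaussian mechanism with error $\gamma$.
   * (c) Replace each $\theta_j$ by $\theta_j-\tilde g_j-9L\gamma$.
3. Output $\theta$.

The recursive call is valid because $|A|^2\le(16Lk/\lambda_0)^2=k'$. There are at most $L$ rounds, and each has at most $L$ iterations of (a).

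Recursion occurs only when $k>t^2$, so by induction there are at most $k$ calls in all. Each call uses Fact 4 at most $3L^2$ times. With probability $1-O(1/N)$, none of these uses fails.

### 5.3 Error Guarantees

**Lemma 12.** *If no use of Fact 4 fails, then $\mathsf{Dist}(Q,k,\eta)$ has error at most $\eta$.*

*Proof.* We induct on the depth of the recursion. By the inductive hypothesis, each shortcut is sound and exceeds the true distance by at most $2\gamma$. A path for pair $j$ therefore has profit at most $b_j$.

We claim that, at the start of the round with parameter $B$, at most $B$ of the $b_j$ are positive and all are at most $2\gamma N$. This holds in the first round. Assume it for a given round. Dropping paths of nonpositive profit, we may take every optimal routing in this round to have at most $B$ paths, all of positive profit.

*Step (a).* Using true shortest paths gives $\mathrm{val}(B)\ge\sum_jb_j$ at the start.

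Consider one iteration. By Lemma 10, some candidate $A$ has $\mathrm{val}(\lambda;A)=\mathrm{val}(\lambda)$. There are at most $\exp(16L^2B/\lambda)$ candidates, and $\lambda\le B$. So the selected set falls short of $\mathrm{val}(\lambda)$ by at most

$$\frac{2\lambda}{\epsilon_0}\left(\frac{16L^2B}\lambda+10\log N\right)\le\gamma B .$$

Take a routing that attains $\mathrm{val}(\lambda;A)$. In each path, replace the part between its first and last vertices in $A$ by the new shortcut. By soundness of the old shortcuts, this lengthens the path by at most $2\gamma$. Only heads and tails now use edges of $G$, so the load is at most $\lambda/2$.

Hence the new $\mathrm{val}(\lambda/2)$ is at least the old $\mathrm{val}(\lambda)$ minus $3\gamma B$. At the end of (a),

$$\mathrm{val}(\lambda_0)\ge\sum_jb_j-3L\gamma B.\tag{5}$$

*Step (b).* Allowing pair $j$ raises $F$ by an amount between 0 and $b_j$. Thus $0\le g_j\le b_j$.

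Fix a routing that attains $\mathrm{val}(\lambda_0)$, and sample its paths according to $J_p$. Discard a sampled path if one of its edges carries at least $L$ other sampled paths. What remains has load at most $L$. Given that a path is sampled, it is discarded with probability at most $N(\lambda_0p)^L=N2^{-L}\le1/(4N)$.

Since $\mathrm{val}(\lambda_0)\le2\gamma NB$, Lemma 11 gives

$$\sum_jg_j\ge\Big(1-\frac1{4N}\Big)\mathrm{val}(\lambda_0)\ge\mathrm{val}(\lambda_0)-\gamma B .$$

Together with (5), this yields

$$\sum_j(b_j-g_j)\le4L\gamma B.\tag{6}$$

*Step (c).* Each $\theta_j$ decreases by an amount in $[g_j+8L\gamma,\ g_j+10L\gamma]$. It stays above $d_j$ only if $b_j-g_j>8L\gamma$. By (6), this happens for at most $B/2$ pairs. This proves the claim for the next round.

After the last round, $\theta_j\le d_j$ for all $j$. On the other side, $\min\{\theta_j,d_j\}$ starts at $d_j$. It falls by at most $10L\gamma$ per round, because $g_j\le b_j$. So the output satisfies $\theta_j\ge d_j-10L^2\gamma=d_j-\eta$. ∎

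### 5.4 Privacy Guarantees

The sensitivity bounds above hold for all values of $\theta$ and all shortcuts, sound or not. The following accounting therefore does not depend on earlier steps having succeeded.

* Step 1 has $\ell_2$-sensitivity at most $N$, so it costs $O(L/\gamma^2)$.
* Each selection in (a) costs $O(L^4/\gamma^2)$.
* By Lemma 11 with $c=L$, each step (b) costs $O(L^3\lambda_0/\gamma^2)$.

Write the total cost as $\Gamma(k)/\eta^2$. There are at most $L^2$ recursive calls, each with target error $\gamma=\eta/(10L^2)$. Hence

$$\Gamma(k)\le O(L^{10}\lambda_0)+100L^6\,\Gamma(k'),\tag{7}$$

where the last term is absent if there is no recursion.

*Proof of Theorem 2.* Let $\rho=\epsilon^2/(16\log(1/\delta))$, so that $1/\sqrt\rho=4U$.

(a) With our parameters, (7) reads $\Gamma(k)\le CL^{17}\sqrt k+\frac t2\Gamma(k/t^2)$ for an absolute constant $C$. By induction, $\Gamma(k)\le2CL^{17}\sqrt k$. Take $\eta=(2CL^{17}\sqrt k/\rho)^{1/2}$, and apply Lemma 12 and Fact 4.

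(b) We use the sampling reduction of [FLL22, CGK+23]. Let $h=\lceil N^{1/3}\rceil$, and let $S$ consist of $\lceil10(N/h)\log N\rceil$ independent uniform vertices. Fix one shortest path for each pair. With probability $1-O(1/N)$, the head and tail of each of these paths with respect to $S$ have at most $h$ edges.

At cost $\rho/2$, release the edge weights by the Gaussian mechanism with error $\tau=O(\sqrt{L/\rho})$. At cost $\rho/2$, release the distances in $S\times S$ by part (a), with error $\eta=O(L^9\sqrt{N/(h\rho)})$. Add $\tau$ and $\eta$ respectively, so that all released values are overestimates.

Output the distances in the graph that has the released weights and the released $S\times S$ shortcuts. No output is below the true distance. Following a head, one shortcut and a tail overshoots by at most $4h\tau+2\eta=O(N^{1/3}L^9/\sqrt\rho)$.

(c) Suppose all pairs have the same source $r$, so $k\le N$. Define heads and tails with respect to $A\cup\{r\}$. All heads are then empty, and the proof of Lemma 12 uses only shortcuts that leave $r$.

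We may therefore recurse on $\{r\}\times A$, which is again a single-source instance. The parameters become $\lambda_0=16Lt$ and $k'=k/t$. For any $t\ge L^3$ there are still at most $k$ calls. Now (7) reads

$$\Gamma(k)\le O(L^{11}t)+100L^6\,\Gamma(k/t),$$

and the recursion has depth at most $\log N/\log t$. Choosing $t=L^3\exp(\sqrt{\log N\log L})$ gives $\Gamma(N)=\exp\big(O(\sqrt{\log N\log\log N})\big)$. Take $\eta=\sqrt{\Gamma(N)/\rho}$. ∎
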